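\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem*{corA}{Corollary A}
\newtheorem*{conj}{Conjecture}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\cX}{\mathcal X}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\bchi}{{\boldsymbol\chi}}
\newcommand{\ov}{\overline}

\title{Large character sums to almost all moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Introduction}

Let $\chi$ be a non-principal Dirichlet character modulo $q$, and put
$$
S(x,\chi)=\sum_{n\le x}\chi(n),\qquad \Delta(x,q)=\max_{\chi\ne\chi_0}|S(x,\chi)|.
$$
Building on work of Montgomery and Vaughan \cite{MV}, Granville and Soundararajan \cite{GS} deduced from the Generalized Riemann Hypothesis (GRH) that $\Delta(x,q)=o(x)$ once $\log x/\log\log q\to\infty$. At the critical lengths $x=(\log q)^B$ they proved, for prime $q$, that
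\begin{equation}
\rho(B)+o(1)\le \Delta(x,q)/x\le \rho(B/2)+o(1), \tag{1}
\end{equation}
where $\rho$ is the Dickman function and the upper bound assumes GRH. They predicted that the lower bound is the truth.

The $2$ in (1) is the same as the $2$ in Littlewood's conditional bound $|L(1,\chi)|\le(2e^\gamma+o(1))\log\log q$. It arises because GRH controls $\chi(p)$ only for primes beyond $\log^2q$. If one asks only about almost all $q$, the large sieve stops at the same place. In this paper we pass this point, unconditionally, for all the characters to almost every prime modulus. For example:

\begin{corA}
Given $B,\epsilon>0$ there is an $\eta>0$ such that, for all but $O(Q^{1-\eta})$ primes $q\le Q$,
$$
\Delta(x,q)\le\big(\rho(6B/11)+\epsilon\big)x\qquad\text{where } x=(\log q)^B.
$$
\end{corA}

Thus for almost all primes $q$ every non-principal character satisfies $|S(\log^2q,\chi)|\le0.92\log^2q$. At this length the upper bound in (1) is trivial.

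Such bounds come from approximating $S(x,\chi)$ by its part over smooth numbers. Write $\Psi(x,y;f)$ for the sum of $f(n)$ over the $n\le x$ having no prime factor above $y$, and $\Psi(x,y)=\Psi(x,y;1)$. The following is Conjecture 1 of \cite{GS}.

\begin{conj}
For some $A>0$ one has $S(x,\chi)=\Psi(x,y;\chi)+o(\Psi(x,y;\chi_0))$ with $y=(\log q+\log^2x)(\log\log q)^A$, uniformly in $\chi\ne\chi_0$ and $1\le x\le q$.
\end{conj}

The theorems of \cite{GS} concern the estimate
\begin{equation}
S(x,\chi)=\Psi(x,y;\chi)+o(\Psi(x,y)), \tag{2}
\end{equation}
whose error term is equivalent to the conjectured one when $q$ is prime. Their Theorem 2 gives (2) on GRH for $y\ge\log^2q\log^2x(\log\log q)^{12}$. Their Theorem 1 gives it for $y\ge\log q\log x(\log\log q)^5$, with at most $q^{1-1/\log x}$ exceptional characters.

Since then Hough \cite{Ho} has shown that the Conjecture requires $A\ge1$; see \cite{Mu} and \cite{DZZ2} for further lower bounds. Dong, Zhao and Zhou \cite{DZZ} proved it on GRH for $x\ge q^a$ and $A>6$, and showed that it implies the Riemann Hypothesis for all non-principal $L(s,\chi)$. The zero-free half-plane $\operatorname{Re}s>7/8$ in the recent preprint \cite{QRH} (slightly enlarged in \cite{Liu}) leads, by the method of \cite{GS}, to (2) for all $q$ and $y\ge(\log q)^{8+\epsilon}$. For $y=(\log q)^A$ and short sums, the large sieve leaves $Q^{2/A+o(1)}$ exceptional characters of conductor at most $Q$ (compare Proposition 2.2 of \cite{GS2}). When $A\le2$ this allows an exception to every modulus.

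We shall prove (2) for short sums with $y=(\log q)^{11/6+\epsilon}$, for almost all primes $q$ and with no exceptional characters. We shall reach the conjectured $y$, with any $A>1$, if $q^\epsilon$ exceptional characters are allowed. We shall also see that the Conjecture is false as it stands for certain highly composite moduli.

\section{Statement of results}

We begin with the main result.

\begin{theorem}\label{T1}
Let $\frac{11}6<A\le2$ and $\epsilon>0$. There are constants $C,\eta>0$ such that the following holds for all but $O(Q^{\frac{11}{6A}+\epsilon})$ primes $q\le Q$. For every non-principal $\chi\pmod q$ and every $1\le x\le q$,
$$
S(x,\chi)=\Psi(x,y;\chi)+O\big(y^{-\eta}\Psi(x,y)\big)\qquad\text{whenever}\qquad y\ge(\log q)^A+(\log x)^C.
$$
\end{theorem}

For $\log x\le(\log q)^{1/C}$ this $y$ is smaller, by a power of $\log q$, than the one obtained from GRH in \cite{GS}. Corollary A follows at once, since $\Psi(x,x^{1/u})\sim\rho(u)x$. The proof also gives:

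\begin{corollary}\label{C1}
Given $\epsilon>0$ there is an $\eta>0$ such that, for all but $O(Q^{1-\eta})$ primes $q\le Q$,
$$
\max_{\chi\ne\chi_0}|L(1,\chi)|\le\big(\tfrac{11}6+\epsilon\big)e^\gamma\log\log q.
$$
\end{corollary}

Next we take $y$ as small as in the Conjecture. Here $q$ need not be prime.

\begin{theorem}\label{T2}
Let $A>1$, $0<\sigma<\frac12$ and $\epsilon>0$. There is an $\eta>0$ such that all but $O(Q^{1+2\sigma+\epsilon})$ of the pairs $(q,\chi)$, with $3\le q\le Q$ and $\chi$ a character $\pmod q$, satisfy
$$
S(x,\chi)=\Psi(x,y;\chi)+O\Big(\frac{\Psi(x,y)}{(\log\log q)^\eta}\Big)
$$
for all $1\le x\le\exp((\log q)^\sigma)$ and all $y\ge\log q(\log\log q)^A$.
\end{theorem}

So when $\log x=(\log q)^{o(1)}$, a typical modulus has $q^{o(1)}$ exceptional characters. Theorem 1 of \cite{GS}, which holds for every modulus, allows $q^{1-o(1)}$. Taking $\sigma$ small we obtain:

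\begin{corollary}
Fix $B,\epsilon>0$ and let $x=(\log q)^B$. For almost all primes $q$, at most $q^\epsilon$ characters $\chi\pmod q$ have $|S(x,\chi)|>(\rho(B)+\epsilon)x$.
\end{corollary}

The constant $\rho(B)$ is sharp, because by Theorem 3 of \cite{GS} there are $q^{1-o(1)}$ characters with $|S(x,\chi)|>(\rho(B)-\epsilon)x$.

The next result explains why we measure the error against $\Psi(x,y)$.

\begin{theorem}\label{T3}
Let $z$ be large, $q=2\prod_{p\le z}p$ and $x=z^2$. For each $z\le y\le z^{3/2}$ there is a primitive character $\chi\pmod q$ with
$$
|S(x,\chi)-\Psi(x,y;\chi)|\gg\frac{z^{3/2}}{y}\,\Psi(x,y;\chi_0).
$$
Since $z\sim\log q$, the Conjecture fails for every $A$.
\end{theorem}

\begin{remark}
This is elementary. Such moduli and lengths are the ones used in \cite{DZZ}, and without primitivity the failure can also be extracted from Theorem 4 of \cite{GS}. It has no bearing on prime moduli.
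\end{remark}

To treat large $x$ in Theorem \ref{T1} we need the following variant of Theorem 2 of \cite{GS}.

\begin{theorem}\label{T4}
Let $\frac12<\theta<1$ and $A>1/(1-\theta)$. There is an $\eta>0$ with the following property. If $\chi\pmod q$ is non-principal and $L(s,\chi)\ne0$ for $\operatorname{Re}s\ge\theta$, $|\operatorname{Im}s|\le2q^2$, then $S(x,\chi)=\Psi(x,y;\chi)+O(y^{-\eta}\Psi(x,y))$ for $1\le x\le q$ and $y\ge(\log q)^A$.
\end{theorem}

One may take any $A>8$ for all $q$ by \cite{QRH}, and any $A>2$ on GRH. None of our proofs uses \cite{QRH}.

One would like Theorem \ref{T1} for every $A>1$, which would give $\Delta(x,q)\sim\rho(B)x$ in (1) for almost all primes. We have not been able to prove this, and the Conjecture remains open for prime moduli.

\section{The plan of attack}

Throughout, $Q$ is large, $L=\log Q$, and $\E$ denotes the average over a finite set. The letters $c$ and $C$ denote positive constants which may change from line to line. We use the large sieve and the P\'olya--Vinogradov inequality as they are found in \cite{Da}.

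Suppose that many primes $q\in(Q,2Q]$ carry a character which is biased on the primes near $L^A$. Products of these characters should then be biased on a set of about $N^{1-1/A}$ smooth numbers up to $N$. For $A<2$ this set is thinner than the squares. Since every quadratic character is biased on the squares, no inequality valid for all characters and all coefficients can exclude this. (The same obstruction underlies the inverse large sieve problem; see \cite{GH}.) We therefore prove an inequality for non-real characters only.

Let $\cX$ be a set of non-real characters with prime moduli in $(Q,2Q]$. We assume that $\cX$ is closed under conjugation and has at most one conjugate pair to each modulus. Fix $j\ge1$ and put $r=3j$. For $\bchi=(\chi_1,\dots,\chi_r)\in\cX^r$ let $\bchi^*$ be obtained by conjugating the last $2j$ entries. Let $\psi$ and $\psi^*$ be the products of the entries of $\bchi$ and of $\bchi^*$. Let $\cT$ be the set of those $\bchi$ whose $r$ moduli are distinct.

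\begin{prop}\label{key}
For any complex numbers $\beta_n$ put $b(\psi)=\sum_{n\le N}\beta_n\psi(n)$. Then
$$
\sum_{\bchi\in\cT}|b(\psi)b(\psi^*)|^2\ll_j\big(N+Q^{\frac{11j}2+3}\big)\|\beta\|_2^2\,\|\beta\|_1^2.
$$
\end{prop}

The large sieve gives this with $Q^{6j}$ in place of $Q^{11j/2+3}$. Cubic characters and the cubes show that one cannot go below $Q^{9j/2-o(1)}$, so an inequality of this shape cannot take Theorem \ref{T1} below $A=\frac32$.

The idea of the proof is that, up to a small error in mean square, $b(\psi)$ equals the Gauss sum of $\psi$ times a combination of short character sums. The Gauss sum of a product contains factors $\chi(q')\chi'(q)$, where $\chi$ and $\chi'$ have moduli $q$ and $q'$. We cannot detect cancellation in these. In the product of the Gauss sums of $\psi$ and $\psi^*$, however, only $\chi(q')^2$ survives between the two groups of variables, and this does oscillate. We recall a related device, the comparison of two arrangements of the same primes so as to leave a one-sided factor, from the work \cite{Ost} on Ostmann's problem.

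In \S3 we pass from sums over primes to (2), and prove Theorem \ref{T4}. In \S4 we prove a mean value estimate, which is used in \S5 to establish Proposition \ref{key}. This is applied to sums over primes in \S6. Theorems \ref{T1} and \ref{T2} are deduced in \S7, and Theorem \ref{T3} is proved in \S8.

\section{Smooth numbers}

\subsection*{3a. From primes to integers}

Let $\zeta(s,y)=\prod_{p\le y}(1-p^{-s})^{-1}$ and $u=\log x/\log y$, and let $\alpha=\alpha(x,y)$ minimize $x^s\zeta(s,y)$ over $s>0$. For large $y$ with $\log^2x\le y\le x$ we have
\begin{equation}\label{smooth}
y^{1-\alpha}\asymp u\log2u,\qquad \Psi(x,y)\asymp\frac{x^\alpha\zeta(\alpha,y)}{\sqrt{\log x\log y}},\qquad \Psi(x/d,y)\ll\frac{\Psi(x,y)}{d^\alpha}\quad(d\ge1).
\end{equation}
The first two estimates are from \cite{HT}, and the third is Th\'eor\`eme 2.4 of \cite{BT}. As in \S8 of \cite{GS}, we sort integers by their number of large prime factors. Some care is needed to avoid losing powers of $\log y$.

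\begin{prop}\label{crit}
Fix $0<\kappa'<\kappa\le\frac12$, and let $\delta_0>0$ be sufficiently small. Suppose that $2\le y\le x$, that $\log x\le y^{\kappa'}$, and that $y^{-1/2}\le\delta\le\delta_0$. Let $f$ be completely multiplicative with $|f|\le1$ and
\begin{equation}\label{hyp}
\Big|\sum_{P<p\le P'}f(p)p^{it}\Big|\le\delta\Big(\frac yP\Big)^\kappa\frac P{\log P}\qquad(y/2\le P\le x,\ P'\le2P,\ |t|\le x^2).
\end{equation}
Then $\sum_{n\le x}f(n)=\Psi(x,y;f)+O\big((\sqrt\delta+y^{2\kappa'-1})\Psi(x,y)\big)$.
\end{prop}

\begin{proof}
We may assume that $y$ is large. Put $z=y/2$, $\nu=(\kappa-\kappa')/4$ and $\sigma=1-\kappa+2\nu$. Let $F_\ell(v)$ be the sum of $f(p_1\cdots p_\ell)$ over ordered $\ell$-tuples of primes $p_i>z$ with product at most $v$. This vanishes for $v<z^\ell$. We claim that
\begin{equation}\label{Fl}
|F_\ell(v)|\le\Big(\frac{C\sqrt\delta\,z}{\log z}\Big)^\ell\Big(\frac v{z^\ell}\Big)^\sigma\qquad(z^\ell\le v\le x).
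\end{equation}
This is clear for $\ell=0$. For $\ell\ge1$ restrict to a box $P_i<p_i\le2P_i$, where $P_i=2^{a_i}z$ with integers $a_i\ge0$, and write $\prod P_i=wz^\ell\le v$. Let $\mu$ be the measure which places the mass $f(p_1\cdots p_\ell)$ at $\log(p_1\cdots p_\ell)$ for each tuple in the box. The box contributes $\mu(I)$ for an interval $I$ of length at most $\ell$. Convolve $1_I$ with $TK(T\,\cdot)$, where $K$ is a fixed Schwartz function of integral $1$ with Fourier transform supported in $[-1,1]$. This gives, for $T\ge2$,
$$
|\mu(I)|\ll\log(2\ell T)\sup_{|t|\le T}\Big|\int e^{it\xi}\,d\mu(\xi)\Big|+\sup_{|J|=1/T}|\mu|(J),
$$
where $J$ runs over intervals. If $T\le x^2$, the first supremum is at most $(2\delta z/\log z)^\ell w^{1-\kappa}$ by \eqref{hyp}.

Put $T_0=2\delta^{-\ell}w$. If $T_0\le\sqrt z$ take $T=T_0$. The Brun--Titchmarsh inequality, applied to $p_1$, then gives $|\mu|(J)\le(Cz/\log z)^\ell w/T\le(C\delta z/\log z)^\ell$. Otherwise take $T=(2z)^\ell w\le x^2$. Then $J$ contains $O(1)$ points of the support of $\mu$, so that $|\mu|(J)\ll\ell!\le y^{\ell/2}\le(\sqrt\delta z/\log z)^\ell$. In both cases $\log(2\ell T)\ll\ell\log T_0\le C^\ell\delta^{-1/2}w^\nu$. Hence the box contributes at most $(C\sqrt\delta z/\log z)^\ell w^{\sigma-\nu}$. The sum of $w^{-\nu}$ over all boxes is at most $C^\ell$, and \eqref{Fl} follows.

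Write $\alpha=\alpha(x,y)$, $\alpha'=\alpha(x,z)$ and $\lambda=y^{1-\alpha}/\log y$. By \eqref{smooth} we have $z^{1-\alpha'}\asymp y^{1-\alpha}\ll\log x\le y^{\kappa'}$, so that $\alpha'\ge\sigma+\nu$. Define $e(d)$ by
$$
\sum_de(d)d^{-s}=\exp\Big(\sum_{p>z}\sum_{k\ge2}\frac{f(p)^k}{kp^{ks}}\Big),\qquad\text{so that}\qquad\sum_{d>1}\frac{|e(d)|}{d^{\alpha'}}\ll z^{1-2\alpha'}\ll y^{2\kappa'-1}.
$$
Comparing Euler products, with $m$ running over $z$-smooth integers, we find that
$$
\sum_{n\le x}f(n)=\sum_{\ell\ge0}\frac1{\ell!}\sum_de(d)\sum_mf(m)F_\ell\Big(\frac x{dm}\Big).
$$
The term $\ell=0$, $d=1$ is $\Psi(x,z;f)$. With $v=x/(dz^\ell)$, \eqref{smooth} gives
$$
\sum_{m\le v}(v/m)^\sigma\ll\sum_{a\ge0}2^{a\sigma}\Psi(v/2^a,z)\ll(dz^\ell)^{-\alpha'}\Psi(x,z).
$$
Using \eqref{Fl} for the remaining terms we obtain
\begin{equation}\label{atz}
\sum_{n\le x}f(n)-\Psi(x,z;f)\ll(\sqrt\delta\lambda+y^{2\kappa'-1})e^{C\sqrt\delta\lambda}\Psi(x,z).
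\end{equation}
Since $x^{\alpha'}\zeta(\alpha',z)\le x^\alpha\zeta(\alpha,z)$, we also have
$$
\Psi(x,z)\ll\Psi(x,y)\prod_{z<p\le y}(1-p^{-\alpha})\ll e^{-c\lambda}\Psi(x,y).
$$
So for small $\delta_0$ the right side of \eqref{atz} is $\ll(\sqrt\delta+y^{2\kappa'-1})\Psi(x,y)$. The restriction of $f$ to $y$-smooth integers also satisfies \eqref{hyp}. Applying \eqref{atz} to it, and subtracting, completes the proof.
\end{proof}

\subsection*{3b. Proof of Theorem \ref{T4}}

We use Lemma 8.2 of \cite{GS}, viewing $\chi$ as a character $\pmod{q^2}$. Under our hypothesis it states that, for $|t|\le q^2$ and $2\le v\le2q$,
\begin{equation}\label{logL}
\log L(1+it,\chi)=\sum_{2\le n\le v}\frac{\Lambda(n)\chi(n)}{n^{1+it}\log n}+O\big(v^{\theta-1}\log q\log^2v\big).
\end{equation}
Taking differences, discarding prime powers and summing by parts, we find that the left side of \eqref{hyp}, with $f=\chi$, is $\ll P^\theta\log q\log^2P$. Choose $1/A<\kappa<1-\theta$. Then \eqref{hyp} holds with $\delta\asymp y^{1/A-\kappa}$, and Proposition \ref{crit} applies with $\kappa'=1/A$. (Here and below, the case $y>x$ is trivial.) \qed

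\section{The $2j$-th moment of an average of characters}

Fix a Schwartz function $V\ge0$ with $V\ge1$ on $[-1,1]$, such that $\widehat V(\xi)=\int V(v)e^{-2\pi iv\xi}\,dv$ is supported in $[-1,1]$. For primitive $\psi\pmod m$ let $g(\psi)=\tau(\psi)/\sqrt m$ be the normalized Gauss sum. A \emph{short sum of length} $H\ge1$ is a function of the form
$$
D(\psi)=H^{-1/2}\sum_{0<|h|\le H}c_h\ov\psi(h),\qquad|c_h|\le1.
$$
A \emph{combination of weight} $W$ of given functions is their integral against a complex measure of total variation at most $W$.

\begin{lemma}\label{pois}
Let $X,M\ge1$ and $K\ge2$. Let $\phi$ be a character to a squarefree modulus $d$ with at most $K$ prime factors. There is a combination $\Phi(\psi)$, of weight $O_K(1)$, of functions $m^{it}\ov\psi(a)D(\psi)$ such that
$$
\sum_{n\in\mathbb Z}V(n/X)\psi(n)\phi(n)=\sqrt X\,g(\psi)\psi(d)\phi(m)\Phi(\psi)
$$
for every primitive $\psi$ of conductor $m\in(M,KM]$ coprime to $d$. Here $t$ is real, $a$ is a positive integer, and $D$ is a short sum of length at most $2KMd/X$ with $c_h=0$ unless $(h,d)=1$.
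\end{lemma}

\begin{proof}
By Poisson summation and the Chinese Remainder Theorem the sum equals
$$
g(\psi)\psi(d)\phi(m)\frac X{d\sqrt m}\sum_{h\ne0}\ov\psi(h)\tau(\phi,h)\widehat V\Big(\frac{hX}{md}\Big),
$$
where $\tau(\phi,h)=\sum_{b\bmod d}\phi(b)e^{2\pi ibh/d}$ has modulus at most $\sqrt{d(h,d)}$. Let $\omega$ be a smooth function equal to $1$ on $[0,\log K]$ and supported in $[-1,\log2K]$. The function $u\mapsto\omega(u)e^{-u/2}\widehat V(\xi e^{-u})$ has derivatives bounded uniformly in $\xi$, and it vanishes if $|\xi|>2K$. So it equals $\int k(\xi,t)e^{itu}\,dt$, where $k(\xi,t)\ll(1+t^2)^{-1}$ and $k(\xi,t)=0$ for $|\xi|>2K$.

Insert this with $u=\log(m/M)$ and $\xi=hX/(Md)$. Only $|h|\le H:=2KMd/X$ contribute, and $X/\sqrt{Md}\asymp\sqrt{X/H}$. Write $h=ah_1$, where $a\mid d^\infty$ and $(h_1,d)=1$. For given $a$ and $t$ the sum over $h_1$ contributes to $\Phi$ the function $m^{it}\ov\psi(a)$ times a short sum of length $H/a$, with a coefficient $\ll((a,d)/a)^{1/2}(1+t^2)^{-1}$. Finally $\sum_{a\mid d^\infty}((a,d)/a)^{1/2}\le5^K$.
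\end{proof}

The next result is a Lindel\"of bound on average for products of characters from an arbitrary dense family. The combination of reflection with positivity follows Heath-Brown \cite{HB1}, \cite{HB2}.

\begin{prop}\label{mom}
Let $\lambda_1,\dots,\lambda_R$, with $1\le R\le Q$, be non-principal characters to prime moduli in $(Q,2Q]$, no modulus occurring more than twice. Put $\Gamma(a,b)=\E_i\lambda_i(a)\ov{\lambda_i}(b)$. For each integer $j\ge0$ and $1\le X\le Q^{j+2}$,
$$
\sum_{a,b\le X}|\Gamma(a,b)|^{2j}\ll_jXQ^2(Q/R)^j.
$$
\end{prop}

\begin{proof}
We use induction on $j$, the case $j=0$ being trivial. Since $|\Gamma|\le1$, the case $j-1$ allows us to assume that $X>Q^{j+1}$. Inserting the weight $V(a/X)V(b/X)$ and expanding, we see that our sum is at most
\begin{equation}\label{expand}
\E_{i_1,\dots,i_{2j}}\Big|\sum_{n\in\mathbb Z}V(n/X)\,\lambda_{i_1}\cdots\lambda_{i_j}\ov{\lambda_{i_{j+1}}\cdots\lambda_{i_{2j}}}(n)\Big|^2.
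\end{equation}
Given a tuple, let $I$ be the set of positions whose modulus occurs only once in it. There are $O(R^j)$ tuples with $I$ empty, and they contribute $\ll X^2R^{-j}\le XQ^2(Q/R)^j$.

Now fix $I$ with $|I|=s\ge1$, and fix the indices outside $I$. The character in \eqref{expand} is $\psi\phi$, where $\psi$ is the product over $I$ and $\phi$ is fixed. Here $\psi$ is primitive with conductor in $(Q^s,(2Q)^s]$, and $\phi$ has squarefree modulus $d\le(2Q)^{j-s/2}$ coprime to that conductor. By Lemma \ref{pois} and Cauchy's inequality, the square in \eqref{expand} is at most $X$ times a non-negative combination, of weight $O(1)$, of functions $|D(\psi)|^2$. Each $D$ has length $H\ll Q^sd/X\ll Q^{s/2-1}$.

By positivity we may now let the indices in $I$ run freely. Put $j'=[(s-1)/2]$, so that $j'<j$, $2j'\le s$ and $H\le Q^{j'+2}$. Treating positive and negative $h$ separately, we get
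$$
\E|D(\psi)|^2\le\frac4H\sum_{a,b\le H}|\Gamma(a,b)|^s\le\frac4H\sum_{a,b\le H}|\Gamma(a,b)|^{2j'}\ll Q^2(Q/R)^j
$$
by the induction hypothesis. Averaging over the other indices, and summing over $I$, gives the result.
\end{proof}

\section{Non-real characters: Proof of Proposition \ref{key}}

Implied constants in this section depend on $j$. Put $R=|\cX|$, so that $R\le Q$. Divide $\bchi\in\cX^r$ into three consecutive blocks $\bchi_0,\bchi_1,\bchi_2\in\cX^j$. Let $\psi_i$ be the product of the characters in $\bchi_i$, and $m_i$ the product of their moduli. Thus $\psi=\psi_0\psi_1\psi_2$ and $\psi^*=\psi_0\ov{\psi_1\psi_2}$.

\begin{lemma}\label{tri}
Let $f_0,f_1,f_2$ be functions on $\cX^j$ bounded by $1$. Let $D_1,D_2$ be short sums of lengths $H_1,H_2\le Q^{j/2+1}$. Then
$$
\sum_{\bchi\in\cX^r}f_0(\bchi_0)f_1(\bchi_1)f_2(\bchi_2)\,\psi_0(m_1m_2)^2D_1(\psi)D_2(\psi^*)\ll Q^{\frac{5j}2+3}.
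$$
\end{lemma}

\begin{proof}
Open $D_1$ and $D_2$, with variables $h$ and $h'$. For fixed $\bchi_0,h,h'$ the sums over $\bchi_1$ and $\bchi_2$ separate. By Cauchy's inequality our sum is therefore at most $R^{3j}(H_1H_2)^{-1/2}\max(U_1,U_2)$ in modulus, where
$$
U_i=\sum_{h,h'}\E_{\bchi_0}\Big|\E_{\bchi_i}f_i(\bchi_i)\psi_0(m_i)^2\,\ov{\psi_i}(h)\psi_i(h')\Big|^2.
$$
Let $\Gamma_1$ and $\Gamma_2$ be the averages in Proposition \ref{mom} for the lists $(\chi)_{\chi\in\cX}$ and $(\chi^2)_{\chi\in\cX}$. The second list consists of non-principal characters because no $\chi\in\cX$ is real.

Expand the square in $U_i$. Write $\xi,\xi'$ for the two copies of $\psi_i$, and $m,m'$ for the two copies of $m_i$. The average over $\bchi_0$ is $\Gamma_2(m,m')^j$, and so
$$
U_i\le4\,\E\,|\Gamma_2(m,m')|^j\Big|\sum_{a\le H_1H_2}w(a)\xi(a)\ov{\xi'}(a)\Big|.
$$
Here $w(a)$ counts the factorizations $a=hh'$ with $1\le h\le H_1$ and $1\le h'\le H_2$, so crudely $w(a)\ll Q$. Each integer arises as $m$ for $O(1)$ blocks. Hence Proposition \ref{mom} gives both
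$$
\E|\Gamma_2(m,m')|^{2j}\ll R^{-2j}\sum_{a,b\le(2Q)^j}|\Gamma_2(a,b)|^{2j}\ll Q^{2-j}(Q/R)^{3j}
$$
and
$$
\E\Big|\sum_aw(a)\xi(a)\ov{\xi'}(a)\Big|^2=\sum_{a,b}w(a)w(b)|\Gamma_1(a,b)|^{2j}\ll H_1H_2Q^4(Q/R)^j.
$$
By Cauchy's inequality $U_i\ll(H_1H_2)^{1/2}Q^{3-j/2}(Q/R)^{2j}$. The lemma follows, as $R\le Q$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
We may assume that $N\ge Q^{11j/2}$ and $\|\beta\|_1=1$, so that $|b|\le1$. Call a function of $\bchi$ \emph{split} if it has the form $\prod_{i\le r}F_i(\chi_i)$ with $|F_i|\le1$. Then $b(\psi)$ and $b(\psi^*)$ are combinations of weight $1$ of split functions. The indicator of $\cT$ is a combination of weight $r^r$ of split functions. Indeed, colour the primes independently at random with $r$ colours. The probability that the modulus of $\chi_i$ has colour $i$ for every $i$ is $r^{-r}$ on $\cT$, and $0$ elsewhere.

\smallskip
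\emph{Step 1: approximating $b$.} Define $T:\ell^2(\mathbb Z)\to\mathbb C^\cT$ by $(Tu)(\bchi)=\sum_nV(n/N)^{1/2}u_n\psi(n)$. Regarding $b$ as a vector in $\mathbb C^\cT$, we have $b=Tu$ for some $u$ with $\|u\|_2\le\|\beta\|_2$. The matrix $G=TT^*$ has entries
$$
G(\bchi,\bchi')=\sum_nV(n/N)\psi(n)\ov{\psi'}(n)\ll N.
$$
Let $\mathbf c=(G+N)^{-1}b$. Then
$$
\|T^*\mathbf c\|_2^2+N\|\mathbf c\|_2^2=\langle b,\mathbf c\rangle=\langle u,T^*\mathbf c\rangle\le\tfrac14\|u\|_2^2+\|T^*\mathbf c\|_2^2,
$$
whence
\begin{equation}\label{cnorm}
N\|\mathbf c\|_2^2\le\|\beta\|_2^2\qquad\text{and}\qquad N\|\mathbf c\|_1^2\le Q^{3j}\|\beta\|_2^2.
\end{equation}
Write $G=G_0+G_1$, where $G_0$ retains the entries for which $\psi$ and $\psi'$ have the same conductor. Each row and column of $G_0$ has $O(1)$ non-zero entries, so its operator norm is $O(N)$. Therefore
\begin{equation}\label{dec}
b=v+e,\qquad v=G_1\mathbf c,\qquad\|e\|_2^2=\|(G_0+N)\mathbf c\|_2^2\ll N\|\beta\|_2^2.
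\end{equation}

\emph{Step 2: the shape of $v$.} We claim that on $\cT$
\begin{equation}\label{shape}
v(\bchi)=\sqrt N\,g(\psi)\,\Theta(\bchi),
\end{equation}
where $\Theta$ is a combination of weight $O(\|\mathbf c\|_1)$ of functions $F(\bchi)D(\psi)$, with $F$ split and $D$ a short sum of length at most $Q^{j/2+1}$. It suffices to prove this for each column $G_1(\cdot,\bchi')$, with weight $O(1)$.

Let $d$ be the conductor of $\psi'$. Classify $\bchi$ according to the set $I$ of positions whose modulus divides $d$, and according to the characters in these positions. There are $O(1)$ classes, and their indicators are split. The column vanishes on a class unless the complement $J$ of $I$ is non-empty. On such a class write $\psi=\psi_I\psi_J$, with conductors $m_I$ and $m_J$, where $\psi_I$ is fixed. Apply Lemma \ref{pois} to $\psi_J$, with $\phi=\psi_I\ov{\psi'}\pmod d$ and $X=N$. The resulting short sums have length $\ll Q^{6j}/N\le Q^{j/2}$. The factors $\psi_J(d)$, $\phi(m_J)$, $m_J^{it}$ and $\ov{\psi_J}(a)$ are split. So is $g(\psi_J)/g(\psi)$, because
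\begin{equation}\label{twist}
g(\psi_I\psi_J)=g(\psi_I)g(\psi_J)\psi_I(m_J)\psi_J(m_I).
\end{equation}
Finally $\ov{\psi_J}(h)=\psi_I(h)\ov\psi(h)$ for $(h,d)=1$, so each short sum in $\psi_J$ is a short sum in $\psi$. This proves \eqref{shape}.

\smallskip
\emph{Step 3: multiplying the Gauss sums.} Put $\xi=\psi_1\psi_2$. Applying the rule \eqref{twist} to $\psi_0\xi$ and $\psi_0\ov\xi$, and using $g(\xi)g(\ov\xi)=\xi(-1)$, we find that on $\cT$
$$
g(\psi)g(\psi^*)=g(\psi_0)^2\,\xi(-1)\,\psi_0(m_1m_2)^2.
$$
Write $b^*(\bchi)=b(\bchi^*)$, and similarly for $v$ and $e$. By \eqref{shape} and our opening remarks, $\sum_\cT\ov{bb^*}vv^*$ is a combination, of weight $O(N\|\mathbf c\|_1^2)$, of sums of the type in Lemma \ref{tri}. Here $g(\psi_0)^2$ is absorbed into $f_0$, and is taken to be $0$ if $\bchi_0$ has a repeated modulus. By \eqref{cnorm},
$$
\sum_\cT\ov{bb^*}\,vv^*\ll Q^{\frac{11j}2+3}\|\beta\|_2^2.
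$$
Now let $\Sigma=\sum_\cT|bb^*|^2$. Since $bb^*=vv^*+eb^*+e^*b-ee^*$ and $|b|\le1$, Cauchy's inequality gives
$$
\Sigma\le\Big|\sum_\cT\ov{bb^*}\,vv^*\Big|+2\Sigma^{1/2}\|e\|_2+\|e\|_2^2.
$$
The proposition follows from this and \eqref{dec}.
\end{proof}

\section{Applications to sums over primes}

A product of biased characters need not be biased. We arrange that it usually is by passing to a subfamily, using an energy increment of the kind familiar from weak regularity lemmas \cite{FK}.

\begin{lemma}\label{reg}
Let $(f_q)_{q\in\cU_0}$ be a non-empty finite family of functions bounded by $1$ on a finite set, and let $0<\nu,\tau\le\frac12$. There is a subset $\cU$ with $|\cU|\ge\exp(-O_\tau(\nu^{-2}))|\cU_0|$ such that the following holds, with $\mu=\E_{q\in\cU}f_q$. For each function $F$ bounded by $1$, at most $\tau|\cU|$ elements $q\in\cU$ have $|\E_p(f_q(p)-\mu(p))F(p)|>\nu$.
\end{lemma}

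\begin{proof}
Write $\|\mu\|^2=\E_p|\mu(p)|^2$, and begin with $\cU=\cU_0$. Suppose that the conclusion fails for some $F$, so that $|\cU|\ge2$. After multiplying $F$ by a power of $i$, we find a subset $\cU'$ of size $\lceil\tau|\cU|/4\rceil\le|\cU|/2$ on which $\operatorname{Re}\E_p(f_q-\mu)F\ge\nu/2$. Let $\mu'$ and $\mu''$ be the means over $\cU'$ and its complement, and let $\vartheta=|\cU'|/|\cU|$. Then $\|\mu'-\mu\|\ge\nu/2$, and
$$
\vartheta\|\mu'\|^2+(1-\vartheta)\|\mu''\|^2\ge\|\mu\|^2+\vartheta\|\mu'-\mu\|^2\ge\|\mu\|^2+\tau\nu^2/16.
$$
So by passing to one of the two parts we increase $\|\mu\|^2$ by at least $\tau\nu^2/16$, while keeping a proportion at least $\tau/4$ of $\cU$. This can happen at most $16/(\tau\nu^2)$ times.
\end{proof}

From now on $\E_p$ is the average over the $n_P\sim P/\log P$ primes in $(P,2P]$. If $|a_p|\le1$ then
\begin{equation}\label{power}
\big(\E_pa_p\chi(p)\big)^k=\sum_{n\le(2P)^k}\beta_n\chi(n),\qquad\|\beta\|_1\le1,\qquad\|\beta\|_2^2\le\max_n|\beta_n|\le(k/n_P)^k.
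\end{equation}
Suppose that $N$ is a fixed positive power of $Q$, and that $L^B/3\le P\le e^{\sqrt L}$ with $B>1$ fixed. Take $k=[\log N/\log2P]$. Then $k=o(L)$, $(2P)^k=N^{1-o(1)}$ and $k/n_P\ll L/P\ll P^{1/B-1}$. Hence
\begin{equation}\label{sparse}
(2k/n_P)^k\le N^{1/B-1+o(1)}.
\end{equation}

\begin{prop}\label{primes}
Let $\frac{11}6<A\le2$ and $0<\epsilon<1$. There is a $\kappa\in(0,\frac1{100})$ such that the following holds, uniformly for $L^A/3\le P\le e^{\sqrt L}$ and $|a_p|\le1$. The number of primes $q\in(Q,2Q]$ having a non-principal character $\chi_q$ with $|\E_pa_p\chi_q(p)|\ge P^{-\kappa}$ is $\ll Q^{\frac{11}{6A}+\epsilon}$.
\end{prop}

\begin{proof}
Fix an even integer $j>3/\epsilon$, and put $r=3j$, $\kappa=\epsilon/(100j)$ and $\delta=P^{-\kappa}$. In each case below $k=[\log N/\log2P]$, so that $\delta^k\ge N^{-\kappa}$. Note that $11/(6A)\ge11/12$.

If $P>L^3$ take $N=Q^2$. The large sieve, with \eqref{power} and \eqref{sparse}, bounds the number of $q$ by $Q^2N^{-2/3+2\kappa+o(1)}\ll Q^{3/4}$. So we may suppose that $P\le L^3$.

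To count the quadratic $\chi_q$ take $N=Q^{1/2}$. By reciprocity $\chi_q(p)=(\frac{\pm q}p)$, with the sign depending only on $q$. So their number is at most
$$
N^{2\kappa}\sum_{|m|\le2Q}\Big|\E_pa_p\Big(\frac mp\Big)\Big|^{2k}.
$$
Expand the power. The proportion of $2k$-tuples of primes whose product is a square is at most $(2k/n_P)^k$. For any other tuple the sum over $m$ is $\ll Q^{1/2}L$, by P\'olya--Vinogradov. By \eqref{sparse} the total is at most $Q^{17/22+\kappa+o(1)}\ll Q^{4/5}$.

It remains to bound the set $\cU_0$ of those $q$ for which $\chi_q$ is non-real. Let $f_q$ be $\chi_q$ times a constant of modulus $1$, chosen so that $\E_pa_pf_q(p)\ge\delta$. Apply Lemma \ref{reg} with $\nu=\delta^r/(2r)$ and $\tau=1/(8r)$. Since $\nu^{-2}\ll L^{18j\kappa}\le\sqrt L$, the resulting set satisfies $|\cU_0|\le Q^{o(1)}|\cU|$. We may assume that $|\cU|\ge2r^2$. Also $\E_p|\mu(p)|\ge\delta$, so that $\E_p|\mu(p)|^r\ge\delta^r$.

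Choose $q_1,\dots,q_r\in\cU$ independently at random. For half of the indices $i$ put $(F_i,\mu_i)=(f_{q_i},\mu)$, and for the other half put $(F_i,\mu_i)=(\ov{f_{q_i}},\ov\mu)$. Then
$$
F_1\cdots F_r-|\mu|^r=\sum_{i\le r}\mu_1\cdots\mu_{i-1}(F_i-\mu_i)F_{i+1}\cdots F_r.
$$
In the $i$-th term the cofactor of $F_i-\mu_i$ does not depend on $q_i$. So with probability at least $1-r\tau=\frac78$ every term has average at most $\nu$ in modulus, and then $|\E_pF_1\cdots F_r|\ge\delta^r/2$.

Let $\cX=\{\chi_q,\ov{\chi_q}:q\in\cU\}$ and $\bchi=(\chi_{q_1},\ov{\chi_{q_2}},\dots,\chi_{q_{r-1}},\ov{\chi_{q_r}})$. As $j$ is even, the last paragraph applies to both $\bchi$ and $\bchi^*$. The $q_i$ are distinct with probability at least $\frac34$. Hence at least $|\cU|^r/2$ elements of $\cT$ have both $|\E_p\psi(p)|$ and $|\E_p\psi^*(p)|$ at least $\delta^r/2$.

Now apply Proposition \ref{key} with $N=Q^{11j/2}$ and $b(\psi)=(\E_p\psi(p))^k$. Using \eqref{power} and \eqref{sparse} we get
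$$
|\cU|^{3j}(\delta^{3j}/2)^{4k}\ll Q^3N^{1/A+o(1)}.
$$
Therefore $|\cU|\le Q^{\frac{11}{6A}+\frac1j+22j\kappa+o(1)}$, which suffices.
\end{proof}

\section{Implications for character sums: Proofs of Theorems \ref{T1} and \ref{T2}}

In both theorems it is enough to treat $Q<q\le2Q$. For $x\le e^{\sqrt L}$, condition \eqref{hyp} need only be checked, up to a constant factor, for $Q^{o(1)}$ sums. Indeed, we may round $P$ down to a multiple of $\frac12$, and $P'$ down to an integer, without changing the sum. We may also round $t$ to a multiple of $e^{-2\sqrt L}$, which changes it by $O(1)$. Each remaining sum has the form $n_P\E_pa_p\chi(p)$ with $|a_p|\le1$.

\begin{proof}[Proof of Theorem \ref{T1}]
We may assume that $\epsilon<1$. Apply Proposition \ref{primes}, with $\epsilon/2$ in place of $\epsilon$, to each of these sums. After discarding $O(Q^{\frac{11}{6A}+\epsilon})$ primes $q$ we have, for all non-principal $\chi\pmod q$,
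\begin{equation}\label{good}
\sum_{P<p\le P'}\chi(p)p^{it}\ll\frac{P^{1-\kappa}}{\log P}\qquad\big(L^A/2\le P\le e^{\sqrt L},\ P'\le2P,\ |t|\le e^{2\sqrt L}\big).
\end{equation}
By Theorem 12.2 of \cite{Mo}, the $L$-functions of primitive characters of conductor at most $2Q$ have in total $\ll(Q^2T)^{3(1-\theta)}(\log QT)^{14}$ zeros with real part at least $\theta\ge\frac12$ and height at most $T$. So after discarding a further $O(Q^{1/2})$ primes, the hypothesis of Theorem \ref{T4} holds with $\theta=0.99$.

Take $C=\max(2/\kappa,204)$. If $x\le e^{\sqrt L}$ then Proposition \ref{crit} applies, by \eqref{good}, with $\kappa'=\kappa/2$ and $\delta\asymp y^{-\kappa}$. If $x>e^{\sqrt L}$ then $y\ge(\log q)^{101}$, and Theorem \ref{T4} applies.
\end{proof}

\begin{proof}[Deduction of Corollary \ref{C1}]
For the primes $q$ just retained, use \eqref{logL} with $t=0$ and $v=L^{200}$. By \eqref{good} the primes in $(L^A,v]$ contribute $o(1)$. Hence $L(1,\chi)\sim\prod_{p\le L^A}(1-\chi(p)/p)^{-1}$. Now take $A$ close to $\frac{11}6$ and apply Mertens' theorem.
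\end{proof}

For Theorem \ref{T2} we take moments far beyond the range of the large sieve, and use the fact that a non-zero integer has few divisors. This is the principle of Gallagher's larger sieve \cite{Ga}. It is used for lower bounds on character sums in \cite{DZZ2}.

\begin{proof}[Proof of Theorem \ref{T2}]
Fix $\kappa$ with $\sigma<\kappa<\min(\frac12,\sigma+\frac\epsilon4)$, and put $Y=L(\log L)^{(A+1)/2}$. Let $Y\le P\le e^{\sqrt L}$ and $Z=n_P/L$. Then $Z\to\infty$ uniformly, since $A>1$. Also $\log P\ll\log L+\log Z$, so that $P/Y\ll Z\log Z$. Take $k=\lceil L/\log Z\rceil$. Then $k=o(L)$ and $Q\le Z^k\le Q^{1+o(1)}$, so in \eqref{power} we have $\|\beta\|_2^2\le Z^{-k}\le1/Q$. By orthogonality,
$$
\sum_{Q<q\le2Q}\ \sum_{\chi\bmod q}|\E_pa_p\chi(p)|^{2k}\le2Q\sum_{a,b}|\beta_a\beta_b|\sum_{\substack{Q<q\le2Q\\ q\mid a-b}}1\ll Q+Q\max_{n\le X}d(n),
$$
where $X=(2P)^k$ and $d$ is the divisor function. Now $X\ge Q$ and $\log X\ll k\log L+L$. So for $n\le X$,
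$$
\log d(n)\ll\frac{\log X}{\log\log X}\ll k+\frac L{\log L}=o(L).
$$
The number of pairs $(q,\chi)$ with $|\E_pa_p\chi(p)|\ge(Y/P)^\kappa$ is therefore at most $Q^{1+o(1)}(P/Y)^{2\kappa k}\le Q^{1+2\kappa+o(1)}$.

Discard these pairs for each of the $Q^{o(1)}$ sums described above. For the remaining pairs \eqref{hyp} holds with $\delta\asymp(Y/y)^\kappa\ll(\log L)^{-\kappa(A-1)/2}$. Since $\log x\le y^\sigma$, Proposition \ref{crit} with $\kappa'=\sigma$ completes the proof.
\end{proof}

\section{Proof of Theorem \ref{T3}}

The integers up to $x=z^2$ which are coprime to $q$ are $1$ and the primes in $(z,x]$. Hence
$$
S(x,\chi)-\Psi(x,y;\chi)=\sum_{y<p\le x}\chi(p),\qquad\Psi(x,y;\chi_0)\le\pi(y)\ll\frac y{\log z}.
$$
Let $n=\pi(x)-\pi(y)\asymp z^2/\log z$ and $k=[\log q/(4\log x)]\asymp z/\log z$. The number of primitive characters $\pmod q$ is $\varphi^*=\prod_{2<p\le z}(p-2)=q^{1-o(1)}$. For distinct $a$ and $b$ coprime to $q$, the sum of $\chi(a)\ov\chi(b)$ over them equals $\sum_{d\mid(q,a-b)}\varphi(d)\mu(q/d)$, which is at most $|a-b|$ in modulus. Therefore
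$$
\sum_{\chi\ \mathrm{primitive}}\Big|\sum_{y<p\le x}\chi(p)\Big|^{2k}\ge\varphi^*\,k!\,(n-k)^k-x^{3k}\ge\tfrac12\varphi^*\,k!\,(n-k)^k,
$$
as $x^{3k}\le q^{3/4}$. So some primitive $\chi$ has $|\sum_{y<p\le x}\chi(p)|\gg\sqrt{kn}\gg z^{3/2}/\log z$, and the theorem follows. \qed

\end{document}
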